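\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Chevalley--Shephard--Todd and $F$-purity]{A Chevalley--Shephard--Todd theorem for $F$-pure invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}

\begin{document}
\begin{abstract}
We consider a finite group $G$ of linear transformations of a vector space $V$ over a field $k$ of characteristic $p\geq5$. We prove that $k[V]^G$ is a polynomial ring if and only if it is $F$-pure and all point stabilizers are generated by pseudo-reflections. The representation is arbitrary. The statement fails in characteristics $2$ and $3$.

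It is enough that $G$ itself is generated by pseudo-reflections when $k[V]^G$ is Cohen--Macaulay, when $G$ is $p$-solvable, or when $\dim V<p$.
\end{abstract}
\maketitle

\section*{Introduction}
Let $G<\GL(V)$ be a finite group, where $V$ has dimension $n$ over a field $k$ of characteristic $p>0$. A {\em pseudo-reflection} is an element $s$ for which $s-1$ has rank one, and a {\em pseudo-reflection group} is a group generated by such elements. We call $G$ {\em coregular} if $k[V]^G$ is a polynomial ring. A {\em point stabilizer} is the pointwise stabilizer in $G$ of a linear subspace. Following Dufresne--Jeffries~\cite{DJ}, we call $G$ {\em rigid} if all point stabilizers, $G$ included, are pseudo-reflection groups.

When $p$ does not divide $|G|$, the coregular groups are exactly the pseudo-reflection groups, by the theorem of Chevalley--Shephard--Todd. Serre~\cite{Serre} showed that coregular groups are rigid in every characteristic. The converse was conjectured by Kac and is false; see~\cite{Chen} for its history. So an additional condition is needed.

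Broer~\cite{Broer2005} proposed the {\em direct summand property}, that is, the splitting of $k[V]^G\subseteq k[V]$ over $k[V]^G$. He conjectured that pseudo-reflection groups with this property are coregular. He proved this for abelian groups~\cite{BroerA} and, using the classification of Kemper--Malle~\cite{KM}, for irreducible groups~\cite{Broer}. Recently Chen~\cite{Chen} proved it for $p$-groups and announced a paper on the general case. Chen also proved the Kemper--Malle conjecture: a pseudo-reflection group is coregular if the point stabilizers of all non-zero subspaces are.

In this article we replace the direct summand property by {\em $F$-purity}, the purity of the Frobenius endomorphism of $k[V]^G$. A direct summand of $k[V]$ is $F$-pure and Cohen--Macaulay, but $F$-purity is much weaker. For instance it holds for all permutation groups. Singh~\cite{Singh} showed that it can fail for symplectic groups.

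We show that for $p\geq5$ a group is coregular if and only if it is rigid and its invariant ring is $F$-pure, cf.\ Theorem~\ref{main}. No classification is used, and Examples~\ref{three} and~\ref{two} show that the bound on $p$ is sharp. We then show that for pseudo-reflection groups rigidity can be omitted under any one of three mild conditions, cf.\ Theorem~\ref{second}. One of them is Serre's condition $(S_3)$, so for $p\geq5$ this strengthens Broer's conjecture. We have not been able to omit rigidity unconditionally.

The first section contains what we need about point stabilizers. In the second section we state the results, give the examples and set up the tools. The proofs are completed in the third section.

\section{$F$-purity and point stabilizers}
We write $S=k[V]$ and $R=S^G$. The properties we consider are unaffected by extending $k$; for $F$-purity this follows from Fedder's criterion~\cite{Fedder}. So we take $k$ algebraically closed. The point stabilizers are then the groups $G_v$ with $v\in V$. The ring $R$ is $F$-pure if and only if there is an additive map $\varphi:R\to R$ with $\varphi(1)=1$ and $\varphi(a^pb)=a\varphi(b)$.

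For a finite extension $R\subseteq A$ put
$$\tau(A/R)=\{\psi(1);\ \psi\in\Hom_R(A,R)\}.$$
The direct summand property says that $\tau(S/R)=R$. If $A$ is normal and Galois over $R$, and unramified in codimension one, then the trace generates $\Hom_R(A,R)$ over $A$, so $\tau(A/R)=\Tr(A)$. The next lemma is standard.

\begin{lemma}\label{standard}
{\rm(i)} $R$ is regular at the image of $v$ if and only if $G_v$ is coregular. Coregularity and $F$-purity pass to point stabilizers.

{\rm(ii)} If $R$ is $F$-pure and $G'\leq G$ contains all pseudo-reflections of $G$, then $S^{G'}$ is $F$-pure.

{\rm(iii)} If $R$ is $F$-pure, then $\tau(A/R)$ is a radical ideal.
\end{lemma}

\begin{proof}
(i) The map $V/G_v\to V/G$ is \'etale at the image of $v$. Translation by $v$ is an automorphism of $V/G_v$ taking the origin to that point. For a graded ring both properties can be tested at the origin.

(ii) The extension is \'etale in codimension one. So $\varphi$ extends to $S^{G'}$ in codimension one, and then everywhere by normality.

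(iii) If $\psi(1)=a^p$, then $x\mapsto\varphi(\psi(x^p))$ is $R$-linear and sends $1$ to $a$.
\end{proof}

\begin{theorem}\label{pgroup}
Let $G$ be a pseudo-reflection group, let $K=G_v$, and let $W$ be the subgroup generated by the pseudo-reflections in $K$. Then $K/W$ is a $p$-group.
\end{theorem}

\begin{proof}
For a pseudo-reflection $s$ with hyperplane $x_s=0$ put $\Delta_s=x_s^{-1}(s-1)$. Let $E\subseteq\End_R(S)$ be the algebra generated by $S$ and the $\Delta_s$. It contains $G$, and it is graded and bounded below.

Write $\Delta\in E$ as $\sum a_gg$ with $a_g\in\Frac S$. For a prime divisor $Y\subset V$ with inertia group $G_Y$, the sum of the $a_g$ over any coset $G_Y\gamma$ is regular along $Y$. Indeed, this condition on all $Y$ holds for $1$ and is preserved under left multiplication by $S$ and by $G$. It is also preserved by $\Delta_s$: either $x_s$ is a unit along $Y$, or $s\in G_Y$ and the new coset sum is $\Delta_s$ applied to the old one.

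If $Y$ passes through $v$, then $G_Y\subseteq W$. So the sums over cosets of $W$ are regular at $v$, and we can define
$$\Phi:E\to k[K/W],\qquad \Phi(\Delta)=\sum_{C\in K/W}\Big(\sum_{g\in C}a_g\Big)(v)\cdot C.$$
This map is surjective and $K$-equivariant, and $\Phi(f\Delta)=f(v)\Phi(\Delta)$ for $f\in S$. Since $s-1=x_s\Delta_s$, the group $G$ acts trivially on $E/S_+E$. Hence $K$ acts trivially on the quotients of the filtration $\Phi(E_{\leq a})$. So it acts unipotently on $k[K/W]$.
\end{proof}

\section{Main results and tools for the proof}

\begin{theorem}\label{main}
Let $p\geq5$. A finite group $G<\GL(V)$ is coregular if and only if it is rigid and $k[V]^G$ is $F$-pure.
\end{theorem}

\begin{theorem}\label{second}
Let $p\geq5$, and let $G$ be a pseudo-reflection group such that $k[V]^G$ is $F$-pure. Then $G$ is coregular in each of the following cases.

{\rm(a)} $k[V]^G$ satisfies $(S_3)$; for example, it is Cohen--Macaulay.

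{\rm(b)} $n<p$.

{\rm(c)} $H^1(\bar G,M)=H^1(\bar G,M^*)=0$ for every composition factor $M$ of $V$, where $\bar G$ is the image of $G$ in $\GL(M)$.
\end{theorem}

The vanishing in (c) holds when $\bar G$ is trivial or has a non-trivial normal subgroup of order prime to $p$. So (c) covers all $p$-solvable groups.

The next two groups are rigid and solvable, and their invariant rings are singular $F$-pure hypersurfaces. We use Fedder's criterion~\cite{Fedder}: a graded hypersurface $f=0$ is $F$-pure if and only if $f^{p-1}$ contains a monomial with all exponents less than $p$.

\begin{example}\label{three}
Let $p=3$. Let $G$ be the group of order $162$ that fixes $x_1,x_2$ and acts on $y,z_1,z_2$ by
\begin{gather*}
y\mapsto\pm(y+a_1x_1+a_2x_2),\\
z_1\mapsto z_1+a_1y-a_1^2x_1+b_1x_2,\qquad z_2\mapsto z_2+a_2y-a_2^2x_2+b_2x_1,
\end{gather*}
where $a_i,b_i\in\F_3$.

All involutions are conjugate to the reflection $s:y\mapsto-y$. So to check rigidity it suffices to consider $g\in G_v$ with sign $+$. If $a=0$, then $g$ is a product of at most two transvections fixing $v$. If $a\neq0$, then $y(v)\in\F_3x_1(v)+\F_3x_2(v)$, so after conjugation $s\in G_v$. Multiplying $g$ by $(gsg^{-1})s$ then reduces to $a=0$.

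The form $q=y^2+x_1z_1+x_2z_2$ changes by $\F_3$-multiples of $x_1x_2$. This gives the invariants
$$T=y^4-\sum(x_iz_i^3+x_i^3z_i)+(x_1^2+x_2^2)q,\qquad Z=q^3-x_1^2x_2^2q.$$
Let $N_i$ be the product of the nine conjugates of $z_i$. Then $R$ has rank $2$ over the polynomial ring $P=k[x_1,x_2,T,N_1,N_2]$, and its trace zero part is reflexive, hence free. Modulo $(x_1,x_2)$ we have $T\equiv y^4$ and $Z\equiv y^6$. No quadratic invariant is congruent to $y^2$, since it would have to lie in $q+k[x_1,x_2]$. Hence $R=P\oplus PZ$, with one relation of degree $12$.

Restricting to $z_1=z_2=0$ shows that modulo $(N_1,N_2)$ this relation is
$$Z_1^2=T_1^3+x_1^2x_2^2T_1^2,$$
where $T_1=T+(x_1^2-x_2^2)^2$ and $Z_1=Z-(x_1^2+x_2^2)(x_1^2-x_2^2)^2$. The monomial $(x_1x_2T_1Z_1)^2$ gives $F$-purity.
\end{example}

\begin{example}\label{two}
Let $p=2$ and take coordinates $x_1,x_2,x_3,y_0,\ldots,y_3$. For $0\neq a\in\F_2^3$ put $\alpha=\sum a_ix_i$. Let $s_a$ fix the $x_i$ and send $y_0$ to $y_0+\alpha$ and $y_i$ to $y_i+a_i\alpha$. These seven transvections generate an elementary abelian group of order $64$.

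Consider a point with $x\neq0$. Applying a suitable $\F_2$-linear map $k\to\F_2$, we see that its stabilizer lies in that of a point with $0\neq x\in\F_2^3$. The latter is generated by three $s_a$ with independent centers. A product of these fixes a point only if each factor does. So $G$ is rigid.

There are invariants $y_0^2+\sum x_iy_i$, $\xi=\sum(x_iy_i^2+x_i^2y_i)$ and
$$N_1=y_1^4+x_1^3y_1+\sum_{i=1}^3b_i(y_i^2+x_iy_i)+x_2x_3(x_2+x_3)(y_0+y_1+y_2+y_3),$$
where $b=(x_1^2+x_2^2+x_2x_3+x_3^2,\,x_2^2,\,x_3^2)$. Define $N_2,N_3$ by symmetry. Then
$$\xi^2+x_1x_2x_3\xi=x_1^2N_1+x_2^2N_2+x_3^2N_3.$$
Together with the $x_i$ these invariants generate a normal hypersurface over which $S$ is finite of degree $64$. So they generate $R$. The monomial $x_1x_2x_3\xi$ gives $F$-purity.
\end{example}

The conditions in Theorem~\ref{main} are necessary by Serre's theorem. By Lemma~\ref{standard} and induction on $|G|$, their sufficiency comes down to the following.

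\begin{proposition}\label{key}
Let $p\geq5$, and let $G$ be a pseudo-reflection group all of whose proper point stabilizers are coregular. If $R$ is $F$-pure, then $G$ is coregular.
\end{proposition}

\subsection{Tools}
Until the end of \S\ref{small} we assume that $G$ is a counterexample to Proposition~\ref{key}. Let $U=V^G$, let $d$ be its codimension and $\fP\subset S$ its ideal. Put $\fp=\fP\cap R$ and $B=R/\fp\subseteq k[U]$. The singular locus of $R$ is exactly $V(\fp)$, so $d\geq2$ by normality.

As in~\cite{Broer}, we let $U$ act by translations. This action commutes with $G$, and it changes a homogeneous element by terms of lower degree. It is transitive on $V(\fp)$, which has the following consequence.

\smallskip
(T) {\em Over a $U$-stable graded algebra between $B$ and $k[U]$, a finitely generated graded module with compatible $U$-action is free.}
\smallskip

Let $\mathcal H$ be the set of proper point stabilizers. For $H\in\mathcal H$ the ring $S$ is free over $S^H$, so $E_H=\End_{S^H}(S)$ is a matrix algebra. Let $D\subseteq\End_R(S)$ be the graded algebra generated by the $E_H$. It contains $S$, and it contains $G$ because $d\geq2$.

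Outside $V(\fp)$ we have $D=\End_R(S)$. Indeed, after completing at the image of $v\notin U$, the ring $S$ becomes a product of local rings permuted transitively by $G$, and $E_{G_v}$ gives all endomorphisms of the factor at $v$.

For a $D$-module $M$ put
$$M_H=\{x\in M;\ \Delta x=\Delta(1)x\text{ for all }\Delta\in E_H\},\qquad M^D=\bigcap_{H\in\mathcal H}M_H.$$
By Morita equivalence $M\mapsto M_H$ is exact and $M=S\otimes_{S^H}M_H$. We call the elements of $M^D$ {\em $D$-invariant}; they are the $x$ for which $s\mapsto sx$ is $D$-linear. In a graded module the elements of least degree are $D$-invariant. An ideal $\fa\subseteq S$ is $D$-stable if and only if it is extended from every $S^H$, and then $\fa M$ is a submodule of $M$.

Let $I=\{s\in S;\ Ds\subseteq\fP\}$ be the largest $D$-stable ideal in $\fP$. It is homogeneous and $U$-stable, and it contains $\fp$. Put
$$L=S/I,\qquad Q=L^D,\qquad J=\{\Delta\in D;\ \Delta(S)\subseteq I\}.$$
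Let $f_1,f_2,\ldots$ be minimal homogeneous generators of $I$, of degrees $d_1\leq d_2\leq\cdots$, and let $\fa_i=(f_1,\ldots,f_i)S$. Since $f_i$ has least degree in $I/\fa_{i-1}$, induction shows that $f_i$ is $D$-invariant and $U$-invariant modulo $\fa_{i-1}$, and that $\fa_i$ is stable under both. The first assertion below adapts the theorem of Kac--Peterson~\cite{KP} on generalized invariants.

\begin{lemma}\label{flag}
The $f_i$ form a regular sequence, of length $d$. The ring $Q$ embeds in $k[U]$, the module $L$ is free over $Q$, and $D/J=\End_Q(L)$.
\end{lemma}

\begin{proof}
The annihilator of $f_i$ modulo $\fa_{i-1}+I^2$ contains $I$ and is $D$-stable. It is proper, homogeneous and $U$-stable, so it lies in $\fP$. Thus it equals $I$, and $I/I^2$ is free over $L$. An ideal of a regular local ring with free conormal module is generated by a regular sequence~\cite{Vas}. The length is $d$ because $\sqrt I=\fP$.

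An element of $Q$ vanishing on $U$ generates a $D$-stable ideal inside $\fP/I$, so it is zero. Freeness follows from (T). By the maximality of $I$, the module $L\otimes_B\Frac B$ is simple over $(D/J)\otimes_B\Frac B$, and its endomorphism ring is $\Frac Q$. By the density theorem the cokernel of $D/J\to\End_Q(L)$ is torsion. It vanishes by (T).
\end{proof}

\begin{lemma}\label{commute}
Let $\fb=\fa_{d-1}$.

{\rm(i)} An element of $D$ that kills $S/\fb$ kills every $D$-module that is free over $S/\fb$.

{\rm(ii)} Let $\bar J\subseteq\bar D$ be the images of $J\subseteq D$ in $\End_k(S/\fb)$. Then $\bar J$ is generated as a right ideal by a vector space of commuting operators.
\end{lemma}

\begin{proof}
(i) Outside $V(\fp)$ the algebra $D$ is locally a matrix algebra over $R$, so there the annihilator of $S/\fb$ is generated by $\fb\cap R$. A free $S/\fb$-module has no non-zero element supported on $V(\fp)$.

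(ii) Write $S=S^U\otimes k[U]$, with $U$ acting on the second factor. An $S$-module with compatible rational $U$-action is obtained from its $U$-invariants by extension of scalars. So with $\mathcal D=\bar D^U$ we have $\bar D=S\mathcal D$ and $\bar J=\bar J^US$.

Let $h$ be the class of $f_d$ and let $r=\dim_kL^U$. Then $(S/\fb)^U$ is free of rank $r$ over $k[h]$, and $\mathcal D$ is a finite graded $k[h]$-algebra. Moreover $\mathcal D\subseteq\Mat_r(\mathcal C)$, where $\mathcal C$ is the algebra of $k[h]$-linear translation invariant operators on $k[h]\otimes k[U]$. These are the formal series in the Hasse derivatives with coefficients in $k[h]$, so $\mathcal C$ is commutative.

A proper $\mathcal D$-submodule of $L^U$ generates a $D$-submodule of $\fP/I$. So $L^U$ is simple, and $\mathcal D\to\End_k(L^U)$ is onto by Burnside's theorem. This map sets $h$ and the Hasse derivatives of positive order equal to zero. An element of degree zero in its kernel is therefore nilpotent on each graded piece of $S/\fb$, and hence nilpotent since $\dim\mathcal D_0<\infty$.

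Homogeneous matrix units thus lift to matrix units $e_{ab}\in\mathcal D$, and $\mathcal D=\Mat_r(\mathcal A)$, where $\mathcal A$ is their centralizer. The projective $\mathcal C$-module $e_{11}\mathcal C^r$ has rank one, so $\mathcal A\cong e_{11}\mathcal De_{11}$ is commutative. The two-sided ideal $\bar J^U$ is generated as a right ideal by $\bar J\cap\mathcal A$.
\end{proof}

We measure the obstructions to lifting $D$-invariants by a form of Bredon cohomology. Let $\Omega=\coprod_{H\in\mathcal H}G/H$. The stabilizer of any $\omega\in\Omega^{a+1}$ belongs to $\mathcal H$. For a $D$-module $M$ let $C^a(M)$ consist of the $G$-equivariant maps $c:\Omega^{a+1}\to M$ with $c(\omega)\in M_{G_\omega}$ for all $\omega$. With the usual alternating differential $\partial$ this is a complex, whose cohomology we denote by $H^a(M)$. Each functor $C^a$ is exact, and $H^0(M)=M^D$.

The next lemma is the only place where Proposition~\ref{key} needs $F$-purity.

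\begin{lemma}\label{degreezero}
For $1\leq a<d$, the module $H^a(S)$ is killed by $\fp$ and is free over $B$ with a basis of degree zero. Moreover $H^1(S)=0$.
\end{lemma}

\begin{proof}
The complex $0\to R\to C^\bullet(S)$ is exact outside $V(\fp)$. Indeed, after completing at the image of $v\notin U$ it consists of the $G_v$-equivariant cochains with values in $\hat S_v$, and a fixed point of $G_v$ in $\Omega$ gives a contraction. Each $C^a(S)$ is a product of polynomial rings $S^H$, so its local cohomology $H^i_\fp$ vanishes for $i<d$. Applying local cohomology to the cone of $R\to C^\bullet(S)$ gives
$$H^a(S)\cong\ker\big(H^{a+1}_\fp(R)\to H^{a+1}_\fp(C^0(S))\big)\qquad(1\leq a<d).$$
This kernel maps to zero in $H_\fp^{a+1}(S)$, so it is killed by $\tau(S/R)$. That ideal is radical and has no zeros outside $V(\fp)$, so it contains $\fp$. By (T) the kernel has a homogeneous $B$-basis $e_1,\ldots,e_r$.

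The Frobenius map $F$ preserves the kernel, and $\varphi$ acts on $H^{a+1}_\fp(R)$ with $\varphi(cF(e))=\varphi(c)e$. Suppose $\sum c_iF(e_i)=0$ with $c_i\in R$. Multiplying by $c_l^{p-1}$ and applying $\varphi$ gives $c_l\in\fp$. So the $F(e_i)$ are independent over $B$. Their span is $U$-stable, so they form a basis by (T). Since $F$ multiplies degrees by $p$, all $e_i$ have degree zero.

A $1$-cocycle $c$ of degree zero gives a homomorphism $g\mapsto c(\omega,g\omega)$ from $G$ to $k$, independent of $\omega$. It vanishes on every $H\in\mathcal H$, hence on $G$. Then $c(\omega_0,\cdot)$ is $G$-invariant and has coboundary $c$. So $H^1(S)=0$.
\end{proof}

Let $j$ be the least positive integer with $H^j(S)\neq0$, or $j=\infty$ if there is none. Thus $j\geq2$. Let $g_1,\ldots,g_i\in\fp$ be a homogeneous $S$-regular sequence, let $\fg$ be the ideal it generates in $S$, and put $R_\fg=R/(g_1,\ldots,g_i)R$. The long exact sequences give, by induction on $i$, that $H^a(S/\fg)=0$ for $0<a<j-i$ and that
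\begin{equation}\label{lift}
R_\fg=(S/\fg)^D\ \text{ if }i<j,\qquad R_\fg\subseteq(S/\fg)^D\ \text{ if }i=j.
\end{equation}
So we may take $f_i\in R$ for $i\leq\min(j,d)$. If $j\geq d$, then $R/(f_1,\ldots,f_d)R\subseteq Q\subseteq k[U]$. Then $d$ elements generate $\fp$ and $R_\fp$ is regular, which is not the case. Therefore
$$2\leq j\leq d-1.$$
Since $\fp$ kills $H^j(S)$, the same induction gives, with $e=\sum\deg g_l$,
\begin{equation}\label{shift}
\begin{aligned}
H^{j-i}(S/\fg)&\cong H^j(S)(-e)&&\text{if }i<j,\\
(S/\fg)^D/R_\fg&\cong H^j(S)(-e)&&\text{if }i=j.
\end{aligned}
\end{equation}

Put $m=d_1+\cdots+d_j$. Consider the exact sequence
$$H^a(S/\fa_{i-1})\to H^a(S/\fa_i)\to H^{a+1}(S/\fa_{i-1})(-d_i).$$
For $0\leq a<j$ its last term vanishes unless $i\geq j-a$. By induction on $i$, for $1\leq a\leq j$ the module $H^a(S/\fa_i)$ vanishes in degrees below $d_1+\cdots+d_{j-a}$. Taking $a=1$ and then $a=0$, we get for all $i\leq d$:
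\begin{equation}\label{bound}
\begin{aligned}
&H^1(S/\fa_i)\text{ vanishes in degrees }<m-d_j,\\
&R\to(S/\fa_i)^D\text{ is onto in degrees }<m.
\end{aligned}
\end{equation}
In particular we may take $f_i\in R$ whenever $d_i<m$.

\begin{lemma}\label{square}
Let $\fg=\fa_{j-1}+Sf$, where $f=f_j$, or $f=f_{j+1}$ in case this lies in $R$. There is a homogeneous $w\in I$ of degree $m-d_j+\deg f$ that is $D$-invariant modulo $\fg$ and does not lie in $R+\fg$. If $f=f_j$, then $w^2\in R+\fg$.
\end{lemma}

\begin{proof}
Let $B'$ be the image of $(S/\fg)^D$ in $k[U]$. We claim that $B'=B$. Suppose first that $B'$ is $U$-stable, as it is for $f=f_j$. Then $B$ and $B'$ are sub-bialgebras of $k[U]$. By~\eqref{shift} the bialgebra $B'/B_+B'$ lives in degree zero and at most one positive degree. An element $x$ of that degree is primitive and has square zero. Applying the comultiplication to $x^2$ gives $2x\otimes x=0$. So $x=0$ and $B'=B$.

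To treat $f=f_{j+1}$, let $g\in\fp$ and let $\epsilon$ be a $1$-cocycle for $S/\fa_{j-1}$. By~\eqref{shift} we have $g\epsilon=\partial c$ for some $c$. All values of $c$ have the same restriction to $U$. This defines an $R$-bilinear, $U$-equivariant pairing
$$\fp\times H^1(S/\fa_{j-1})\to k[U]/B,$$
and $B'/B$ is the set of its values for $g=f$. The pairing vanishes on $f_1,\ldots,f_j$, by the first case. Translation changes $f_{j+1}$ by an element of $\fa_j\cap R=(f_1,\ldots,f_j)R$. So $B'$ is $U$-stable, and the claim follows.

Let $\fn\subset(S/\fg)^D$ be the ideal of elements vanishing on $U$, and let $\bar\fp=\fp R_\fg$. By the claim $\fn/\bar\fp\cong(S/\fg)^D/R_\fg$. Let $w$ represent a non-zero element of least degree; it lies in $I$ by the maximality of $I$.

Now let $f=f_j$. Then $\bar\fp$ is an ideal of $(S/\fg)^D$, and $\fn/\bar\fp$ has a $B$-basis of $U$-invariants of degree $m$. Since $B^U=k$, all its $U$-invariants have degree $m$. The class of $w^2$ is $U$-invariant of degree $2m$, so it is zero.
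\end{proof}

\begin{remark}
For $p=2,3$ these tools still give the criterion with the direct summand property, and hence the theorem of~\cite{Broer}. That property passes to a minimal non-coregular point stabilizer $K$, by~\cite[Theorem~1]{Broer}. It makes the trace of the $p$-group $K/W$ of Theorem~\ref{pgroup} surjective, so $K=W$. Now $\tau(S/S^K)$ is the unit ideal, which gives $j\geq d$ and the contradiction above.
\end{remark}

\section{Details}
Fix $w$ as in Lemma~\ref{square} for $f=f_j$. It does not lift from $S/\fa_j$ to $R$, but its square does. We derive a contradiction, first for $j=d-1$ and then for $j\leq d-2$. After that we prove Theorem~\ref{second}.

\subsection{The case $j=d-1$}
Here $R$ is a family of curves with a cuspidal member. The bound $p\geq5$ enters for the same reason as in Tate's theorem on genus change~\cite{Tate}.

Put $Q'=(S/\fa_{d-1})^D$ and keep the notation $\fn,\bar\fp$. Since $Q$ embeds in $k[U]$, we have $\fn=f_dQ'$. As $\fn/\bar\fp$ is non-zero and generated in degree $m$, we get $d_d=m$, and we may take $f_d=w$. Now $w^2Q'\subseteq\bar\fp$, so the non-zero free $B$-module $\fn/\bar\fp$ is a quotient of $wQ'/w^2Q'\cong B$. Hence $\bar\fp=w^2Q'$, and $1,w$ generate $Q'$ over $R$. Thus
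$$\fp=(f_1,\ldots,f_{d-1},t,z),\qquad t\equiv w^2,\quad z\equiv w^3\pmod{\fa_{d-1}}.$$

Let $\hat R\subseteq\hat S$ be the completions at $\fp$ and $\fP$, and let $\kappa$ be a coefficient field of $\hat R$. Write $f=(f_1,\ldots,f_{d-1})$ and $\fa=f\hat S$. The ring $\hat R$ is generated by $1,z$ over $\kappa[[f,t]]$, and $z^2-t^3\in f\hat R$. Complete the square, apply Weierstrass preparation, absorb the unit into $z$, and remove the term in $t^2$. This is possible since $p\geq5$, and it changes $t,z$ only modulo $f$. We obtain
$$z^2=t^3+at+b,\qquad a,b\in\kappa[[f]].$$
Here $(a,b)\neq(0,0)$. Otherwise $z/t\in\hat R$ by normality, and then $w\in\hat R+\fa$, contrary to the freeness in~\eqref{shift}.

We now allow $w$ to vary modulo $\fa$. Suppose that
$$t=w^2+Y,\qquad z=w^3+Y',\qquad Y,Y'\in\fa^r,\quad r\geq1.$$
Then $at+b\equiv w^3(2Y'-3wY)$ modulo $\fa^{2r}$. The sequence $f$ is regular modulo $w^3$, and $1,w^2$ are independent over $\kappa$ modulo $(\fa,w^3)$. Comparing the terms of least order in $f$ modulo $w^3$ therefore gives $a,b\in(f)^{2r}$. It follows that
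$$Y'\equiv\tfrac32wY\pmod{\fa^{2r}}.$$
It also follows that $r$ is bounded. Choose $w$ with $r$ maximal.

Put $\hat L=\hat S/I\hat S$, and let $y$ be the class of $Y$ in $\fa^r/I\fa^r$. We view $y$ as a form of degree $r$ over $\hat L$ in variables $F_1,\ldots,F_{d-1}$. If $y=0$, then $Y\equiv2wc$ modulo $\fa^{r+1}$ for some $c\in\fa^r$, and $w+c$ contradicts the maximality of $r$. So $y\neq0$.

Modulo $\fa^r$ we have $tw\equiv z$, and $t$ is a non-zero-divisor. So $w$ is $D$-invariant modulo $\fa^r$. For each $H\in\mathcal H$ we can thus replace $w$ by an element of $\hat S^H$ without changing $y$. Hence the coefficients of $y$ lie in $\hat L^D=\Frac Q$. In particular the image $\bar y\in k(U)[F]$ is non-zero.

Filter $\hat S$ by giving each $f_i$ weight $2$ and $w$ weight $r$. The associated graded ring is $\hat L[F,X]$, where $X$ is the initial form of $w$. The initial forms of $t$ and $z$ are
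$$T=X^2+y,\qquad Z=X(X^2+\tfrac32y).$$
The monomials $F^\alpha T^iZ^l$ with $l\leq1$ are independent over $\kappa$. So they span the initial forms of all elements of $\hat R$.

Let $q$ be the largest power of $p$ dividing $|G|$. Since $gw-w\in\fa^r$, the $q$-th elementary symmetric function of $(gw)_{g\in G}$ has initial form $\binom{|G|}{q}X^q\neq0$. Now $q$ is odd and $T$ is even in $X$, so $Z$ divides $X^q$. In $k(U)[F,X]$ this forces $\bar y=0$, a contradiction.

\subsection{The case $2\leq j\leq d-2$}\label{small}
Let $\fg=(g_1,\ldots,g_j)$ and $w$ be as in Lemma~\ref{square}. Here either the $g_i$ are any $j$ homogeneous elements of $R$ generating $\fa_j$, or they are $f_1,\ldots,f_{j-1},f_{j+1}$. We have $w\in S^H+\fg$ for every $H\in\mathcal H$. So for $\Delta\in E_H$, and then by Leibniz's rule for all $\Delta\in D$,
$$[\Delta,w]=\sum_{i=1}^jg_i\Delta_i\qquad\text{with }\Delta_i\in D.$$
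The class $u_i(\Delta)$ of $\Delta_i$ in $D/J$ is well defined, because the $g_i$ form a regular sequence in $I$. We restrict $u_i$ to $J$, where it is a homomorphism of $D$-bimodules. For $\Delta\in J$ and $s\in S$ we have
\begin{equation}\label{action}
\Delta(sw)\equiv\sum g_i\,u_i(\Delta)(s)\pmod{I(\fg+Sw)}.
\end{equation}

\begin{lemma}\label{nonzero}
The map $u_j:J\to D/J$ is non-zero.
\end{lemma}

\begin{proof}
Put $\fg'=(g_1,\ldots,g_{j-1})$ and $\fc=\fg'+g_jI$, and suppose $u_j=0$. Then $J$ kills $(\fg+Sw)/(\fc+Iw)$. By Lemma~\ref{flag} some $\varepsilon\in D$ of degree zero acts on $L$ as a projection onto $Q$. Then $\Delta\varepsilon-\Delta(1)\varepsilon\in J$ for all $\Delta\in D$. So $\varepsilon w$ is $D$-invariant modulo $\fc+Iw$. Since $Iw$ lives in degrees above $\deg w$, it is even $D$-invariant modulo $\fc$. Also $\varepsilon w\equiv w$ modulo $\fg$.

The obstruction to lifting $\varepsilon w$ to $(S/\fg')^D$ lies in $H^1(I/\fg')$, in degree $e=\sum_{i<j}\deg g_i<m$. The module $I/\fg'$ has a filtration with quotients $(S/\fg')(e-m)$ and $(S/\fa_i)(-d_{i+1})$ for $j\leq i<d$. By~\eqref{shift} and~\eqref{bound}, their $H^1$ vanishes in degrees below $m$. So $\varepsilon w$ lifts, and~\eqref{lift} gives $w\in R+\fg$, a contradiction.
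\end{proof}

From now on $g_i=f_i$. If $w$ were in the ideal generated by the $f_i$ of degree less than $m$, which lie in $R$, then $J$ would map $Sw$ into $I^2$. This is excluded by~\eqref{action} and Lemma~\ref{nonzero}. So we may take $w$ to be the first generator $f_l$ of degree $m$.

Suppose $l=d$. Then $f_1,\ldots,f_{d-1}\in R$, and $f_{j+1}$ is among them. Let $w'$ be given by Lemma~\ref{square} for $f=f_{j+1}$. The image of $J\cdot I$ in $I/I^2$ lies in the span of $f_1,\ldots,f_j$. So in~\eqref{action} for $w'$ the coefficient of $f_{j+1}$ vanishes, against Lemma~\ref{nonzero}. Therefore $w\in\fb=\fa_{d-1}$.

Put $\fa'=\fa_j+Sw$ and choose $t=w^2+\sum_{i\leq j}f_iy_i\in R$. For $\Delta\in D$ we have
$$0=[\Delta,t]=\sum f_i\big(2w\Delta_i+[\Delta_i,w]+[\Delta,y_i]\big).$$
Since the $f_i$ form a regular sequence, this gives
\begin{equation}\label{heis}
[\Delta,y_j](s)\equiv-2w\Delta_j(s)\pmod{\fa_j}.
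\end{equation}
In particular $y_j$ is $D$-invariant modulo $\fa'$. So
$$N=\{(x,s)\in S^2;\ x-sy_j\in\fa'\}=\fa'\oplus S\eta,\qquad\eta=(y_j,1),$$
is a $D$-module. The ideal $\fa'$ is a complete intersection contained in $\fb$, so $N/\fb N$ is free over $S/\fb$ with basis $f_1,\ldots,f_j,w,\eta$.

For $\Delta,\Delta'\in J$, formulas~\eqref{action} and~\eqref{heis} give
$$\Delta'\Delta(s\eta)\equiv-2\sum_if_i\,u_i(\Delta')u_j(\Delta)(s)\pmod{IN}.$$
Let $J_0\subseteq J$ be the preimage of the commuting space of Lemma~\ref{commute}(ii). By part (i) of that lemma, its elements commute on $N/\fb N$, and the $u_i$ factor through $\bar J$. Hence
\begin{equation}\label{sym}
u_i(\Delta')u_j(\Delta)=u_i(\Delta)u_j(\Delta')\qquad(\Delta,\Delta'\in J_0,\ i\leq j).
\end{equation}

A translation changes $w$ by an element of $R+\fa_j$, and it changes each $f_i$, $i\leq j$, by an element of $(f_1,\ldots,f_{i-1})R$. So $u_j$ is $U$-equivariant on $J$. Its image is a non-zero $U$-stable ideal of the matrix algebra $D/J$, so it is all of $D/J$.

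The matrices $u_j(\Delta)$ with $\Delta\in J_0$ thus generate the unit right ideal, and they commute by~\eqref{sym}. They cannot all be nilpotent on a common generalized eigenspace. Since $k$ is infinite, some $u_j(\Delta)$ with $\Delta\in J_0$ is therefore invertible over $\Frac Q$. Put $c=u_{j-1}(\Delta)u_j(\Delta)^{-1}$; this is where $j\geq2$ is used. By~\eqref{sym} we have $u_{j-1}=cu_j$ on $J_0$, and hence on $J$.

Both maps are bimodule homomorphisms and $u_j$ is onto, so $c$ is central in $D/J$. Thus $c\in Q$, and it is homogeneous of degree $d_j-d_{j-1}<m$. By~\eqref{bound} it lifts to $R$. For the generators
$$f_1,\ldots,f_{j-2},\quad f_j+cf_{j-1},\quad f_{j-1}$$
of $\fa_j$, the last of the associated maps is $u_{j-1}-cu_j=0$. This contradicts Lemma~\ref{nonzero}, and proves Proposition~\ref{key} and Theorem~\ref{main}.

\subsection{Stabilizers not generated by pseudo-reflections}
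We prove Theorem~\ref{second}. Let $G$ be a non-coregular pseudo-reflection group with $R$ $F$-pure. Let $K$ be a minimal non-coregular point stabilizer, and let $W$ be generated by its pseudo-reflections. Then $K_v\subseteq W$ for $v\notin V^K$. By Proposition~\ref{key} and Theorem~\ref{pgroup}, $K/W$ is a non-trivial $p$-group.

In fact $K$ is a $p$-group. Otherwise $W$ has a non-trivial Sylow subgroup $P$ for another prime, and by the Frattini argument some $p$-element of $K\setminus W$ normalizes $P$. That element fixes a non-zero vector of $[V,P]$, and this vector is not in $V^K$.

Take $g\in K$ of order $p$ modulo $W$, and put $A=S^W$. The group $K/W$ acts freely on $V/W$ outside the image of $V^K$. By Lemma~\ref{standard} the ideal $\Tr(A)=(g-1)^{p-1}A$ of $A^g$ is radical. Hence
\begin{equation}\label{trace}
\text{every element of $A^g$ vanishing on $V^K$ lies in }(g-1)^{p-1}A.
\end{equation}
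The $p$-group $K$ fixes some non-zero linear form vanishing on $V^K$. So there is a $W$-invariant linear form $y$ with
\begin{equation}\label{long}
y\circ(g-1)^{p-1}\neq0.
\end{equation}
This remains true if we multiply $g$ by an element of $W$. It shows that $n\geq p$, which proves (b). It also shows that $V^K$ has codimension at least $p-1\geq4$.

Let $\mathfrak q\subset S^K$ be the ideal of the image of $V^K$. Since $K/W$ acts freely elsewhere, $H^1(K/W,A)$ embeds in $H^2_{\mathfrak q}(S^K)$. A non-zero homomorphism $K/W\to k$ gives a class that survives localization at $\mathfrak q$, because $K$ acts trivially on $k(V^K)$. So $(S^K)_{\mathfrak q}$ has depth two and dimension at least four. It is \'etale over a local ring of $R$. This proves (a).

For (c) we first need to know that $V$ cannot be irreducible. Broer~\cite[Example~1 and \S3]{Broer} gives explicit point stabilizers for the non-coregular irreducible groups listed by Kemper--Malle~\cite{KM}. For $n\geq p\geq5$ there are two kinds.
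\begin{itemize}
\item The unitary, symplectic and orthogonal groups have a non-coregular point stabilizer of a subspace of codimension two. It is given by the anti-hermitian, symmetric or alternating $2\times2$ matrices. This contradicts the codimension bound.
\item The groups $\mathfrak S_{n+2}$ with $p\mid n+2$ and $W_5(E_8)$ have a point stabilizer of order $p$ without pseudo-reflections. Its generator has $(n+2)/p$ Jordan blocks in the first case, and two blocks of size four in the second. But~\eqref{trace} with $W=1$ forces all blocks to have size $1$ or $p$, which is impossible in both cases.
\end{itemize}

Now assume (c) and fix a composition series of $V$. A pseudo-reflection acts non-trivially on at most one factor $M$, and then we say that it has {\em type} $M$. We show that $g$ can be chosen trivial on all factors.

Let $M=V_2/V_1$ be a non-trivial factor, and let $N_M$ be the normal subgroup generated by the pseudo-reflections of type $M$. It maps onto $\bar G$ and acts trivially on $V_1$ and $V/V_2$. So it acts by affine maps on each coset $\mathbb A$ of $M$ in $V/V_1$. Let $T\subset M$ be the finite group of translations that it induces there.

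As an $\F_p\bar G$-module, $M$ is semisimple, isotypic and of infinite length. So $T$ is a direct summand and $M/T\cong M$. By (c), $\bar G$ has a unique fixed point $o$ in $\mathbb A/T$. Suppose a pseudo-reflection $s$ of type $M$ fixes the class of $x\in\mathbb A$. Then $sx-x\in T\cap(s-1)M=(s-1)T$, so
\begin{equation}\label{conj}
\text{some conjugate of $s$ with the same image in $\bar G$ fixes $x$.}
\end{equation}

Apply this to a point above $o$. Each coset then contains a point fixed by a subgroup that maps onto $\bar G$ and is generated by pseudo-reflections of type $M$. There are finitely many subgroups, so one of them fixes a complement of $M$ in $V/V_1$. Its generators fix the preimage $V_0\subset V$ pointwise. Repeating the argument for this subgroup on $V^*\supseteq M^*$, we get a decomposition $V=M\oplus V_0$ and a copy of $\bar G$ in $N_M$ that acts on the first summand only.

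Let $H$ be the point stabilizer of $V_0$. Restriction to $M$ is a retraction of $S^H$ onto $k[V/V_0]^H\cong k[M]^{\bar G}$. So this ring is $F$-pure. By the irreducible case $\bar G$ is coregular on $M$, and hence rigid.

Choose $v$ with $K=G_v$, and let $\mathbb A$ be its coset. The element $g$ fixes both $o$ and the class $\bar v\in\mathbb A/T$. So its image in $\bar G$ fixes $\bar v-o\in M/T\cong M$, and is a product of pseudo-reflections fixing $\bar v$. They lift to pseudo-reflections in the copy of $\bar G$, and by~\eqref{conj} to pseudo-reflections of type $M$ in $W$. Multiplying $g$ by these lifts, for each $M$ in turn, we make it trivial on all factors.

Let $\mathcal T$ consist of $0$ and the operators $s-1$, where $s\in G$ is a pseudo-reflection trivial on all factors. Let $s=1+a$ and $s'=1+a'$ be pseudo-reflections in $G$ that do not share a type. Then $aa'$ has trace zero, so $aa'=0$ or $a'a=0$. In the second case $s'^{-1}ss's^{-1}=1+aa'$. Thus in both cases $aa'\in\mathcal T$.

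It follows that the $\F_p$-span $\mathfrak t$ of $\mathcal T$ is a two-sided ideal in the $\F_p$-span of $G$. It also follows that the elements of $\mathcal T$ with image in a given line, which form an additive group, are stable under right multiplication by $G$. For $b\in\mathcal T$ the operator $b(g-1)$ therefore lies in $\mathcal T$. It kills $V^K$, so $1+b(g-1)\in W$. Hence $y\circ\mathfrak t(g-1)=0$.

Finally write $g=g_0\prod g_M$, with $g_0\in1+\mathfrak t$ and $g_M\in N_M$. Each $g_M$ is trivial on $V_1$, $M$ and $V/V_2$, so $(g_M-1)^3=0$. Modulo $\mathfrak t$ the elements $g_M-1$ for different $M$ annihilate each other, and their sum is $g-1$. So $(g-1)^3\in\mathfrak t$ and $y\circ(g-1)^4=0$. This contradicts~\eqref{long} and proves (c).

\begin{thebibliography}{99}
\bibitem{Broer2005} A.~Broer, {\em The direct summand property in modular invariant theory}, Transform. Groups {\bf10} (2005), 5--27.
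\bibitem{BroerA} A.~Broer, {\em Invariant theory of abelian transvection groups}, arXiv:0709.0712.
\bibitem{Broer} A.~Broer, {\em On Chevalley--Shephard--Todd's theorem in positive characteristic}, arXiv:0709.0715.
\bibitem{Chen} Y.~Chen, {\em The Kemper--Malle conjecture and isolated linear quotient singularities}, arXiv:2610.29849.
\bibitem{DJ} E.~Dufresne and J.~Jeffries, {\em Separating invariants and local cohomology}, Adv. Math. {\bf270} (2015), 565--581.
\bibitem{Fedder} R.~Fedder, {\em $F$-purity and rational singularity}, Trans. Amer. Math. Soc. {\bf278} (1983), 461--480.
\bibitem{KP} V.~G.~Kac and D.~H.~Peterson, {\em Generalized invariants of groups generated by reflections}, in: Geometry Today (Rome, 1984), Progr. Math. {\bf60}, Birkh\"auser, 1985, 231--249.
\bibitem{KM} G.~Kemper and G.~Malle, {\em The finite irreducible linear groups with polynomial ring of invariants}, Transform. Groups {\bf2} (1997), 57--89.
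\bibitem{Serre} J.-P.~Serre, {\em Groupes finis d'automorphismes d'anneaux locaux r\'eguliers}, Colloque d'Alg\`ebre (Paris, 1967), Exp.~8, 1968.
\bibitem{Singh} A.~K.~Singh, {\em Failure of $F$-purity and $F$-regularity in certain rings of invariants}, Illinois J. Math. {\bf42} (1998), 441--448.
\bibitem{Tate} J.~Tate, {\em Genus change in inseparable extensions of function fields}, Proc. Amer. Math. Soc. {\bf3} (1952), 400--406.
\bibitem{Vas} W.~V.~Vasconcelos, {\em Ideals generated by $R$-sequences}, J. Algebra {\bf6} (1967), 309--316.
\end{thebibliography}
\end{document}
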